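\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{Maximal parabolic Eisenstein series of large eigenvalue}
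\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of growth of the degenerate Eisenstein series of type $(k,n-k)$ on $\GL(n)$ for all $n\ge 2k+3$. On compact sets these series are $O(\lambda^{k(n-k-1)/8})$ in terms of the Laplace eigenvalue $\lambda$, and this order is reached at a given point if and only if the corresponding quadratic form is proportional to a rational one. The exponent was previously known for $k=1$, by work of Blomer. We deduce both statements from estimates for Koecher's zeta function of an arbitrary real form, for which a version of the circle method yields an asymptotic formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A basic question about arithmetic manifolds is how large an automorphic form can be in terms of its Laplace eigenvalue. Since the work of Iwaniec and Sarnak~\cite{IS}, power savings over the trivial bound have been found in many settings, including $\GL(n)$~\cite{BM}, but the true exponent is rarely known. Blomer~\cite{Blomer} found it for the degenerate Eisenstein series of type $(1,n-1)$. In this paper we find it for every type $(k,n-k)$ with $|n-2k|\ge3$.

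Let $Q$ be a real positive definite $n\times n$ matrix, write $Q[A]=A^TQA$, and put $\Gamma=\GL_k(\Z)$. For $\operatorname{Re}s>n/2$, Koecher's zeta function~\cite{Koecher} is
\[
Z_k(Q,s)=\sum_{\substack{A\in\Z^{n\times k}/\Gamma\\ \operatorname{rank}A=k}}(\det Q[A])^{-s}.
\]
This is a sum over the sublattices of $\Z^n$ of rank $k$. Restricting it to primitive sublattices gives the Eisenstein series $E_k(Q,s)$ of type $(k,n-k)$, and
\begin{equation}\label{eq.ZE}
Z_k(Q,s)=E_k(Q,s)\prod_{j=0}^{k-1}\zeta(2s-j).
\end{equation}
Since $E_k(Q,s)=(\det Q)^{-s}E_{n-k}(Q^{-1},s)$, we assume throughout that $n\ge2k$. The function $Z_k$ has a meromorphic continuation and a functional equation under $s\mapsto n/2-s$, see~\cite{Maass}. The critical line is $\operatorname{Re}s=n/4$, and the convexity bound is
\begin{equation}\label{eq.convexity}
Z_k(Q,n/4+it)\ll|t|^{kn/4+\eps}.
\end{equation}

For $k=1$ we have Epstein's zeta function. If $n\ge4$, Blomer replaced the exponent $n/4$ by $(n-2)/4$ for all $Q$ and showed that this is optimal. For larger $k$ there are explicit formulae for the Koecher--Maass series of Eisenstein series~\cite{IK}, and these describe averages of $Z_k$ over certain genera of integral forms. A general real form, however, has no associated modular form. For $k\ge2$ we are not aware of an earlier improvement on~\eqref{eq.convexity} valid for all $Q$. Our first result provides one.

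\begin{theorem}\label{thm.upper}
Let $n\ge2k$. For $|t|\ge3$, and uniformly for $Q$ in a compact set, we have
\[
Z_k(Q,n/4+it)\ll|t|^{k(n-k-1)/4+\eps}+|t|^{k(k+1)/4+\eps}.
\]
The same bound holds for $E_k(Q,n/4+it)$.
\end{theorem}

The first term dominates when $n\ge2k+2$. With one further variable we obtain an asymptotic formula in a whole strip. Write $\cP$ for the cone of positive definite $k\times k$ matrices. Call $Y\in\cP$ \emph{resonant} if all the products $Q_{ab}Y_{ij}$ are rational. In this case $A\mapsto e^{\pi i\tr(Q[A]Y)}$ is a periodic function on $\Z^{n\times k}$, and we denote its mean value by $\gamma(Y)$. Define the \emph{singular series}
\begin{equation}\label{eq.series}
\fS(Q,s)=\sum_{\substack{Y\in\cP/\Gamma\\ Y\text{ resonant}}}\frac{\gamma(Y)}{|\Aut Y|}(\det Y)^{s-n/2},
\end{equation}
where $\Aut Y$ is the stabiliser of $Y$ in $\Gamma$. The sum is empty unless $Q$ is proportional to a rational matrix.

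\begin{theorem}\label{thm.main}
Let $n\ge2k+3$, let $\frac{k+1}2<\sigma<\frac{n-k-1}2$ and put
\[
\mu=k\Big(\frac n2-\sigma\Big)-\frac{k(k+1)}4.
\]
\begin{itemize}
\item[(i)] We have $Z_k(Q,\sigma+it)\ll|t|^\mu$ for $|t|\ge3$, uniformly for $Q$ in a compact set.
\item[(ii)] The series~\eqref{eq.series} converges absolutely on $\operatorname{Re}s=\sigma$. There is a constant $c>0$, depending only on $n$, $k$, $\sigma$ and $\det Q$, such that for fixed $Q$ and $t\to+\infty$ we have
\[
|Z_k(Q,\sigma\pm it)|=c\,|\fS(Q,\sigma-it)|\,t^\mu+o(t^\mu).
\]
\item[(iii)] We have $\limsup_{t\to\infty}t^{-\mu}|Z_k(Q,\sigma+it)|>0$ if and only if $Q$ is proportional to a rational matrix.
\end{itemize}
\end{theorem}

We do not prove lower bounds in the three remaining cases $2k\le n\le2k+2$. For $n=2$ and $k=1$ the expected upper bound contains the Lindel\"of hypothesis for the zeta functions of imaginary quadratic fields.

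\subsection{The purity conjecture}
On the symmetric space of positive definite matrices of determinant one, $E_k(\cdot,n/4+it)$ has Laplace eigenvalue $\lambda_t\asymp1+t^2$. If $n>2k$, the zeta factors in~\eqref{eq.ZE} are bounded above and below on the critical line. Multiples of rational matrices are dense, so Theorem~\ref{thm.main} has the following consequence.

\begin{corollary}
Let $n\ge2k+3$, and let $\Omega$ be a compact subset of this symmetric space with non-empty interior. Then
\[
0<\limsup_{t\to\infty}\ \lambda_t^{-k(n-k-1)/8}\sup_{Q\in\Omega}|E_k(Q,n/4+it)|<\infty.
\]
\end{corollary}

Sarnak's purity conjecture~\cite{Sarnak} predicts that such exponents lie in $\frac14\Z$ for Hecke eigenforms on compact arithmetic quotients. Blomer observed that the analogue for Eisenstein series fails when $k=1$ and $n$ is odd. In the range of the corollary, the exponent lies outside $\frac14\Z$ exactly when $k$ and $n$ are both odd.

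\subsection*{Conventions}
We write
\[
R=\frac{k(k+1)}2,\qquad \delta=\frac{k+1}n,\qquad\text{so that}\qquad \frac{kn}2\,\delta=R.
\]
The value of $\eps>0$ may change from line to line. Implied constants may depend on $n$, $k$, $\sigma$, $\eps$ and a compact set containing $Q$. For a matrix, $|X|$ is the largest absolute value of an entry and $\|X\|$ is the operator norm. Between positive definite matrices, $\asymp$ refers to the ordering of quadratic forms. The space of real symmetric $k\times k$ matrices is $\cS\cong\R^R$. We equip $\cP$ with an invariant metric and with the invariant measure $d^*Y=(\det Y)^{-(k+1)/2}dY$.

\section{Theta series and lattices}
Let $\cH=\cS+i\cP$ be the Siegel upper half space. We shall express $Z_k$ through the theta series
\[
\theta(W)=\theta_Q(W)=\sum_{A\in\Z^{n\times k}}e^{\pi i\tr(Q[A]W)}\qquad(W\in\cH).
\]
This is the exponential sum attached to the system of $R$ real quadratic forms given by the entries of $Q[A]$.

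Let $G=\mathrm{Sp}_{2k}(\R)$ and $K=G\cap\mathrm O(2k)$, and give $K$ its Haar probability measure. Put
\[
u(X)=\begin{pmatrix}I&X\\0&I\end{pmatrix},\qquad m(h)=\begin{pmatrix}h&0\\0&h^{-T}\end{pmatrix}.
\]
Then $G/K=\cH$ and $u(X)m(h)\cdot iI=X+ihh^T$. We call two points of $\cH$ \emph{close} if their distance is $O(1)$. For example, $X+iY$ and $X'+iY'$ are close if $Y\asymp Y'$ and $Y^{-1/2}(X-X')Y^{-1/2}$ is bounded.

The group $G$ acts on the Euclidean space $\R^{n\times2k}$ by right multiplication. For a subspace $V$ let $J(V,g)$ be the factor by which $g$ multiplies volumes in $V$, with $J(0,g)=1$. If $g$ has singular values $\rho_i^{\pm1}$ with $\rho_i\ge1$, then
\begin{equation}\label{eq.J}
J(V,g)^{-1}\le(\rho_1\cdots\rho_k)^n\le\|g\|^{kn}.
\end{equation}
Given a lattice $\Lambda\subset\R^{n\times2k}$ and a subspace $V$ spanned by lattice vectors, let $d(V)$ be the covolume of $V\cap\Lambda$ in $V$, with $d(0)=1$. Define
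\[
\alpha(\Lambda)=\max_Vd(V)^{-1}\ge1,\qquad \alpha_\Lambda(g\cdot iI)=\alpha(\Lambda g).
\]
By~\eqref{eq.J}, the function $\alpha_\Lambda$ takes comparable values at close points. By Minkowski's second theorem, $\alpha(\Lambda)\asymp\prod_i\max(1,\lambda_i^{-1})$, where the $\lambda_i$ are the successive minima. In particular the ball of radius $r\ge1$ about the origin contains $O(r^{2kn}\alpha(\Lambda))$ lattice points. The lattice relevant to $\theta$ is
\[
\Lambda_Q=\{(Q^{1/2}A,\,Q^{-1/2}B):A,B\in\Z^{n\times k}\}.
\]
The following form of Weyl's inequality is standard, compare~\cite{Goetze}.

\begin{lemma}\label{lem.weyl}
For $W=X+iY$ we have $\theta(W)\ll(\det Y)^{-n/4}\alpha_{\Lambda_Q}(W)^{1/2}$.
\end{lemma}
\begin{proof}
Write $|\theta(W)|^2$ as a sum over pairs $(A'+A,A')$ and apply Poisson summation in $A'$. This gives
\[
|\theta(W)|^2\ll(\det Y)^{-n/2}\sum_{A,B}\exp\Big(-\frac\pi2\tr(Q[A]Y)-\frac\pi2\tr\big(Q^{-1}[B+QAX]Y^{-1}\big)\Big).
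\]
The last sum is the sum of $e^{-\pi\tr(vv^T)/2}$ over $v\in\Lambda_Qu(X)m(Y^{1/2})$, so it is $O(\alpha_{\Lambda_Q}(W))$.
\end{proof}

Both of our theorems rest on the following mean value estimate.

\begin{theorem}\label{thm.core}
Uniformly in the lattice $\Lambda\subset\R^{n\times2k}$ and in $g\in G$ we have
\[
\int_K\alpha(\Lambda\kappa g)^\delta\,d\kappa\ll\|g\|^\eps\alpha(\Lambda)^\delta.
\]
\end{theorem}

Inequalities of this kind, and the way we pass from subspaces to lattices, are due to Eskin, Margulis and Mozes~\cite{EMM}. The case of $\mathrm{SL}_2$ was applied to theta series by Buterus, G\"otze, Hille and Margulis~\cite{BGHM}. What matters for us is the exact exponent $\delta$ for every $k$. We prove Theorem~\ref{thm.core} in Sections~\ref{sec.geom} and~\ref{sec.aux}. In Section~\ref{sec.circle} we deduce Theorem~\ref{thm.upper}. There we also remove the $\eps$ by using the repulsion between large values of exponential sums. This principle was introduced for one form by Bentkus and G\"otze~\cite{BG}, and for systems by M\"uller~\cite{Mueller} and Rydin Myerson~\cite{Myerson}. In Section~\ref{sec.rational} we show that the singular series of a rational form does not vanish identically.

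\section{Geometric preliminaries}\label{sec.geom}
We also use the notation $J(V,g)$ for subspaces of the symplectic space $\R^{2k}$.

\begin{lemma}\label{lem.isotropic}
If $V\subset\R^{2k}$ is isotropic, then $\int_KJ(V,\kappa g)^{-(k+1)}d\kappa\le1$ for all $g\in G$.
\end{lemma}
\begin{proof}
We may assume $j=\dim V\ge1$. The group $K$ is transitive on the variety of isotropic $j$-planes. The tangent space at $V$ is an extension of $\operatorname{Sym}^2V^*$ by $\operatorname{Hom}(V,V^\perp/V)$. An element $g$ stabilising $V$ therefore acts on it with determinant $\pm J(V,g)^{-(j+1)-(2k-2j)}$. Every element of $G$ is such an element times an element of $K$. Hence for all $g$, the Jacobian of $g$ at $V$ with respect to the $K$-invariant probability measure is $J(V,g)^{-(2k+1-j)}$. Its integral is $1$. Since $2k+1-j\ge k+1$, the lemma follows from H\"older's inequality.
\end{proof}

\begin{lemma}\label{lem.pointwise}
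For every subspace $V\subset\R^{n\times2k}$ there is a constant $C_V$ such that
\[
\int_KJ(V,\kappa g)^{-\delta}d\kappa\le C_V\qquad\text{for all }g\in G.
\]
\end{lemma}
\begin{proof}
Let $V_i\subset\R^{2k}$ consist of the $i$-th rows of those elements of $V$ whose first $i-1$ rows vanish. Choose bases of the $V_i$ and lift them to such elements, obtaining a basis of $V$. Let $v_i$ and $v$ be the exterior products of these bases. The exterior algebra of $\R^{n\times2k}$ is the orthogonal and $G$-invariant sum of the spaces $\bigotimes_i\wedge^{d_i}\R^{2k}$. Since our basis is block triangular, the component of $v$ with $d_i=\dim V_i$ is $v_1\otimes\cdots\otimes v_n$. Thus $\|vg\|\ge\prod_i\|v_ig\|$.

Let $V_i'=V_i\cap V_i^\perp$, which is isotropic. Contracting $v_i$ with the symplectic form $\frac12\dim(V_i/V_i')$ times yields a generator of the top exterior power of $V_i'$. Contraction is linear and $G$-equivariant, so
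\[
J(V,g)\gg_V\prod_{i=1}^nJ(V_i',g).
\]
As $n\delta=k+1$, we conclude by H\"older's inequality and Lemma~\ref{lem.isotropic}.
\end{proof}

Let $\cA_l$ be the finite set of matrices $m(\diag(2^{l_1},\dots,2^{l_k}))$ with integers $l\ge l_1\ge\dots\ge l_k\ge0$. Then $\cA_{l+l'}=\cA_l\cA_{l'}$. Consider a non-negative function $\Phi$ on a right $G$-space which satisfies
\begin{equation}\label{eq.moderate}
\Phi(xg)\le\|g\|^{k(k+1)}\Phi(x)\qquad(g\in G).
\end{equation}
Such a function is $K$-invariant, so
\[
M_g\Phi(x)=\int_K\Phi(x\kappa g)\,d\kappa
\]
depends on $g$ only through $KgK$.

\begin{lemma}\label{lem.concat}
There is a constant $C_0=C_0(k)\ge1$ such that $M_{aa'}\Phi\le C_0M_aM_{a'}\Phi$ whenever $a\in\cA_l$, $a'\in\cA_{l'}$ and $\Phi$ satisfies~\eqref{eq.moderate}.
\end{lemma}
\begin{proof}
We have $M_aM_{a'}\Phi=\int_KM_{a\kappa a'}\Phi\,d\kappa$. Restrict $\kappa$ to the neighbourhood of the identity on which the leading principal minors of sizes $1,\dots,k$ exceed $1/2$. There $\|\wedge^j(a\kappa a')\|\asymp\|\wedge^j(aa')\|$ for $j\le k$, so the two matrices have comparable singular values. By the Cartan decomposition, $a\kappa a'\in Kaa'bK$ with $b$ bounded. Hence $M_{a\kappa a'}\Phi\gg M_{aa'}\Phi$ by~\eqref{eq.moderate}.
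\end{proof}

\section{The auxiliary inequality}\label{sec.aux}
We first make Lemma~\ref{lem.pointwise} uniform in $V$, at the cost of an $\eps$.

\begin{lemma}\label{lem.uniform}
Let $\beta_l$ be the supremum of $\int_KJ(V,\kappa a)^{-\delta}d\kappa$ over all subspaces $V$ and all $a\in\cA_l$. Then $\beta_l\ll2^{\eps l}$.
\end{lemma}
\begin{proof}
The function $\Phi(v)=\|v\|^{-\delta}$ on non-zero decomposable multivectors satisfies~\eqref{eq.moderate}, and $M_a\Phi\le\beta_l\Phi$ for $a\in\cA_l$. By Lemma~\ref{lem.pointwise}, for each $v$ of norm one there is $l(v)\ge1$ with
\[
C_0M_a\Phi(v)<2^{\eps l(v)}\qquad(a\in\cA_{l(v)}).
\]
These finitely many inequalities persist near $v$. By compactness we may therefore take $l(v)\le l_0$ for all $v$, where $l_0$ depends on $\eps$.

Let $l\ge l_0$ and write an element of $\cA_l$ as $aa'$ with $a\in\cA_{l(v)}$ and $a'\in\cA_{l-l(v)}$. Lemma~\ref{lem.concat} gives
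\[
M_{aa'}\Phi(v)\le C_0\beta_{l-l(v)}M_a\Phi(v)\le2^{\eps l(v)}\beta_{l-l(v)}.
\]
By induction, $2^{-\eps l}\beta_l\le\max_{j<l_0}\beta_j$ for all $l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.core}]
Using Lemma~\ref{lem.uniform}, fix $l$ with $C_0(1+(2kn+1)\beta_l)\le2^{\eps l}$. Put $\omega=2^{lkn}$ and
\[
w(V)=\omega^{(\dim V)^2}d(V)^{-1},\qquad\tilde\alpha(\Lambda)=\max_Vw(V).
\]
Then $\tilde\alpha\asymp\alpha$, and $\tilde\alpha^\delta$ satisfies~\eqref{eq.moderate}. Recall from~\cite[Lemma 5.6]{EMM} that $d(V\cap V')d(V+V')\le d(V)d(V')$. If $V\ne V'$ have the same dimension, this implies
\[
w(V)w(V')\le\omega^{-2}w(V\cap V')w(V+V')\le\omega^{-2}\tilde\alpha(\Lambda)^2.
\]
So the set $\mathcal V$ of subspaces with $w(V)>\tilde\alpha(\Lambda)/\omega$ has at most one member in each dimension.

For $a\in\cA_l$, the element $\kappa a$ multiplies each $w(V)$ by $J(V,\kappa a)^{-1}\le\omega$. Therefore
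\[
\tilde\alpha(\Lambda\kappa a)^\delta\le\tilde\alpha(\Lambda)^\delta\Big(1+\sum_{V\in\mathcal V}J(V,\kappa a)^{-\delta}\Big),
\]
whence $C_0M_a\tilde\alpha^\delta\le2^{\eps l}\tilde\alpha^\delta$. Repeated use of Lemma~\ref{lem.concat} gives $M_a\tilde\alpha^\delta\le2^{\eps lj}\tilde\alpha^\delta$ for $a\in\cA_{lj}$. Finally, any $g$ lies in $KabK$ with $b$ bounded, $a\in\cA_{lj}$ and $2^{lj}\ll\|g\|$.
\end{proof}

For a tuple $y$ of positive numbers, or the corresponding diagonal matrix, put
\[
\Delta(y)=\prod_{i<j}\max(y_i/y_j,\,y_j/y_i)^{1/2}.
\]

\begin{corollary}\label{cor.horo}
Let $D=\diag(D_1,\dots,D_k)$ with $0<D_i\le1$. For every lattice $\Lambda$ we have
\[
\int_{|X|\le1}\alpha_\Lambda(X+iD)^\delta\,dX\ll\Delta(D)\|D^{-1}\|^\eps\alpha(\Lambda)^\delta.
\]
\end{corollary}
\begin{proof}
Order the entries so that $D_1\le\dots\le D_k$. Integrate $\alpha_\Lambda^\delta$ over the region $|X|\le1$, $D\le Y\le2D$ against the invariant measure $(\det Y)^{-k-1}dX\,dY$. The result is comparable to $(\det D)^{-(k+1)/2}$ times the integral in question.

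Now use polar coordinates $\kappa\,m(\diag(e^{t_i}))\cdot iI$ with $t_1\ge\dots\ge t_k\ge0$. Throughout our region $e^{2t_i}\asymp D_i^{-1}$. Up to a constant, the density of the measure is
\[
\prod_i\sinh2t_i\prod_{i<j}\sinh(t_i-t_j)\sinh(t_i+t_j)\ll\prod_iD_i^{-(k+1-i)}.
\]
Apply Theorem~\ref{thm.core} to the integral over $\kappa$, and note that $\prod_iD_i^{i-(k+1)/2}=\Delta(D)$.
\end{proof}

We need this estimate on a fundamental domain for $\Gamma$, where the factor $\Delta(D)$ will be cancelled by the narrowness of the cusp. Write $Y\in\cP$ as $N^T\diag(y)N$ with $N$ upper unitriangular, so that
\[
d^*Y=\prod_iy_i^{(k+1)/2-i}\frac{dy_i}{y_i}\prod_{i<j}dN_{ij}.
\]
Let $\cB$ be the Siegel set given by $|N_{ij}|\le1$ and $y_i\le2y_{i+1}$. By reduction theory there is a fundamental domain $\cF$ on which $|N_{ij}|\le\frac12$ and $y_i\le\frac43y_{i+1}$. On $\cB$ we have $Y\asymp\diag(y)$, and the $y_i$ are comparable to the successive minima of the form $Y$. Put
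\[
\hat y_i=\max(y_i,y_i^{-1}),\qquad \hat y=\max_i\hat y_i,\qquad\hgt(Y)=\prod_i\hat y_i.
\]
For $T\ge3$ let $\tau=\tau_T=e^{i/T}$ and define
\[
\alpha_T(Y)=\alpha_{\Lambda_Q}(\tau_TY),\qquad L_T(Y)=\frac{T^{kn/2}}{\alpha_T(Y)},\qquad\cB_T=\{Y\in\cB:\hat y\le T\log^2T\}.
\]
The function $\alpha_T$ is $\Gamma$-invariant and varies by a bounded factor on balls of radius $1/T$. Since $\tau_TY$ is close to $Y+iY/T$, it follows from~\eqref{eq.J} that
\begin{equation}\label{eq.monotone}
L_{T'}(Y)\ll L_T(Y)\qquad(3\le T'\le T).
\end{equation}

\begin{proposition}\label{prop.aux}
We have $L_T(Y)\gg\hgt(Y)^{n/2-\eps}$ on $\cB_T$, and
\begin{equation}\label{eq.aux}
\int_{\cB_T}\alpha_T(Y)^\delta\,d^*Y\ll T^\eps.
\end{equation}
\end{proposition}
\begin{proof}
Divide $\cB_T$ into $O((\log T)^k)$ cells according to the dyadic size of each $y_i$, and fix the tuple $y$ of some point in a cell. Let $j$ be the largest index with $y_j<1$, or $j=0$ if there is none. Split matrices into blocks of sizes $j$ and $k-j$. There is a signed permutation matrix $\iota\in K$ which acts on $\cH$ by
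\[
\begin{pmatrix}W_1&W_2\\W_2^T&W_3\end{pmatrix}\longmapsto
\begin{pmatrix}-W_1^{-1}&W_1^{-1}W_2\\W_2^TW_1^{-1}&W_3-W_2^TW_1^{-1}W_2\end{pmatrix}.
\]
Put $Y_3'=Y_3-Y_2^TY_1^{-1}Y_2$. Then $\iota\cdot\tau Y$ has real part
\[
X(Y)=\begin{pmatrix}-\cos(1/T)Y_1^{-1}&Y_1^{-1}Y_2\\Y_2^TY_1^{-1}&\cos(1/T)Y_3'\end{pmatrix}
\]
and imaginary part $\sin(1/T)\diag(Y_1^{-1},Y_3')$. Let $\Lambda'=\Lambda_Q\iota^{-1}$ and $D=\diag(\hat y_i/T)$. Whenever $Y\asymp\diag(y)$ we obtain
\begin{equation}\label{eq.inverted}
\alpha_T(Y)\asymp\alpha_{\Lambda'}(X(Y)+iD).
\end{equation}

The lattice $\Lambda'$ is a product of two lattices in $\R^{n\times k}$, each with first minimum $\gg1$. So the non-zero vectors $(A,B+AX)$ of $\Lambda'u(X)$ have length $\gg1$, and
\begin{equation}\label{eq.bounded}
\alpha(\Lambda'u(X))\ll1\qquad\text{for all }X\in\cS.
\end{equation}
Together with~\eqref{eq.J} this yields
\[
\alpha_T(Y)\ll\prod_i\max(D_i,D_i^{-1})^{n/2}\ll T^{kn/2}\hgt(Y)^{-n/2}(1+\hat y/T)^{kn}.
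\]
On $\cB_T$ we have $1+\hat y/T\ll\hat y^\eps$, which proves the first assertion.

For the second, note that every unit cube in the coordinates $N_{ij}$ is a fundamental domain for right multiplication by integral unitriangular matrices. The integral over our cell is therefore $O(\Delta(y)^{-1})$ times the integral over the region in which $N_{ij}$ runs from $0$ to $\lceil(y_j/y_i)^{1/2}\rceil$. In this larger region $Y=\eta Y_0\eta$, where $\eta=\diag(y_i^{1/2})$ and $Y_0$ lies in a fixed compact subset of $\cP$.

We have $X(Y)=\hat\eta X(Y_0)\hat\eta$, where $\hat\eta$ arises from $\eta$ by inverting the first $j$ entries. The map $Y_0\mapsto X(Y_0)$ has a smooth inverse, and its Jacobian on the compact set is $\asymp1$. By~\eqref{eq.inverted}, the integral over the larger region is thus
\[
\ll\int_{|X|\ll1}\alpha_{\Lambda'}(\hat\eta X\hat\eta+iD)^\delta\,dX.
\]
This is comparable to an average of $\alpha_{\Lambda'}(\,\cdot+iD)^\delta$ over a box with all sides $\gg1$. Cover the box by unit cubes, and replace each $D_i$ by $\min(D_i,1)$. The replacement costs a power of $\log T$ and does not increase $\Delta(D)$. By Corollary~\ref{cor.horo} and~\eqref{eq.bounded}, the average is $O(\Delta(D)T^\eps)$. Finally $\Delta(D)\le\Delta(y)$, because $|\log(\hat y_i/\hat y_j)|\le|\log(y_i/y_j)|$. So each cell contributes $O(T^\eps)$.
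\end{proof}

\section{The circle method}\label{sec.circle}
Throughout this section $s=\sigma-iT$ with $T\ge3$. This suffices since $Z_k(Q,\bar s)=\overline{Z_k(Q,s)}$. As in Siegel's work on Epstein's zeta function~\cite{Siegel}, we rotate the Mellin integral towards the boundary. The singular terms of $\theta$ are removed by the differential operators of Selberg and Maass, for which we refer to~\cite[\S\S5--7]{Maass}.

Let $\partial_Y$ be the symmetric matrix with entries $\partial/\partial Y_{ii}$ on the diagonal and $\frac12\partial/\partial Y_{ij}$ off it. The operator $\mathscr M=(\det Y)\det(\partial_Y)$ is $\GL_k(\R)$-invariant and satisfies
\begin{equation}\label{eq.cayley}
\mathscr Me^{\tr(SY)}=\det(SY)e^{\tr(SY)},\qquad\mathscr M(\det Y)^z=(\det Y)^z\prod_{j=0}^{k-1}\Big(z+\frac j2\Big).
\end{equation}
Let $\mathscr M'$ be its conjugate under the involution $f(Y)\mapsto(\det Y)^{-n/2}f(Y^{-1})$. Invariant differential operators commute, and the formal adjoint of each is its conjugate under $Y\mapsto Y^{-1}$. Put
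\[
\mathscr D=\mathscr M\mathscr M',\qquad F_T(Y)=\mathscr D_Y\,\theta(\tau Y),\qquad \mathcal I(s)=\int_\cF F_T(Y)(\det Y)^s\,d^*Y.
\]

\begin{lemma}\label{lem.mellin}
We have
\begin{equation}\label{eq.F}
F_T(Y)\ll T^{2k+kn/4}(\det Y)^{-n/4}\alpha_T(Y)^{1/2},
\end{equation}
and the integral of $|F_T(Y)|(\det Y)^\sigma$ over $\cF\setminus\cB_T$ is smaller than any power of $T$. Moreover there is $c_1=c_1(k,\sigma)>0$ such that
\begin{equation}\label{eq.ZI}
|\mathcal I(s)|=(c_1+O(T^{-1}))\,T^{2k+k\sigma-R/2}\,|Z_k(Q,s)|,
\end{equation}
and the factor in brackets is $\asymp1$ for all $T\ge3$.
\end{lemma}
\begin{proof}
Write $Y=hh^T$. For complex symmetric $X$ with $|X|$ at most a small multiple of $1/T$, the point $\tau h(I+X)h^T$ lies in $\cH$ and is close to $\tau Y$. As $\mathscr D$ is invariant of order $2k$, the bound~\eqref{eq.F} follows from Lemma~\ref{lem.weyl} and Cauchy's estimates.

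By~\eqref{eq.cayley}, only matrices $A$ of rank $k$ contribute to $F_T$. They have non-zero last column, so $\tr(Q[A]Y)\gg y_k$ on $\cB$. The same reasoning applies after the transformation
\[
\theta_Q(W)=(\det Q)^{-k/2}\det(W/i)^{-n/2}\theta_{Q^{-1}}(-W^{-1}),
\]
since $\mathscr D$ commutes with the involution above. In that case $\tr(Q^{-1}[A]Y^{-1})\gg y_1^{-1}$. Hence
\[
F_T(Y)\ll(T\hat y)^{O(1)}e^{-c'\hat y/T}\qquad(Y\in\cB)
\]
for some $c'>0$. This proves the second assertion, and shows that $\int_\cF F_T(Y)(\det Y)^zd^*Y$ is entire in $z$.

For large $\operatorname{Re}z$ we unfold, integrate by parts and use
\begin{equation}\label{eq.gamma}
\int_\cP e^{-\tr(SY)}(\det Y)^z\,d^*Y=\Gamma_k(z)(\det S)^{-z},\qquad\Gamma_k(z)=\pi^{k(k-1)/4}\prod_{j=0}^{k-1}\Gamma\Big(z-\frac j2\Big),
\end{equation}
which holds for $\operatorname{Re}S\in\cP$ and $\operatorname{Re}z>(k-1)/2$. By analytic continuation we find
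\[
\mathcal I(s)=2(-\pi i\tau)^{-ks}\,\Gamma_k(s)\,Z_k(Q,s)\prod_{j=0}^{k-1}\Big(\frac j2-s\Big)\Big(s-\frac{n-j}2\Big).
\]
Here $|(-i\tau)^{-ks}|=e^{k\pi T/2-k}$, so~\eqref{eq.ZI} follows from Stirling's formula.
\end{proof}

\subsection{The minor arcs}
A real form has no natural Farey dissection, so we define the \emph{major arcs} by size:
\[
\fM(L)=\{Y\in\cF\cap\cB_T:L_T(Y)\le L\}\qquad(L\ge1).
\]

\begin{lemma}\label{lem.approx}
There are constants $C_1,L_0$ with the following property. If $L\ge L_0$, $T\ge L^{C_1}$ and $Y\in\fM(L)$, then $\hat y\le L^{C_1}$, and there is an integer $1\le q\le L^{C_1}$ such that every $qQ_{ab}Y_{ij}$ lies within $L^{C_1}/T$ of an integer.
\end{lemma}
\begin{proof}
Proposition~\ref{prop.aux} gives $\hat y\le L^{O(1)}$. By~\eqref{eq.J} we may therefore replace $\tau Y$ by $Y+iI/T$ at the cost of a factor $L^{O(1)}$. So the lattice
\[
\big\{\big(T^{-1/2}Q^{1/2}A,\ T^{1/2}Q^{-1/2}(B+QAY)\big):A,B\in\Z^{n\times k}\big\}
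\]
has $\alpha\ge T^{kn/2}L^{-O(1)}$. All its successive minima are $\gg T^{-1/2}$. The standard symplectic form of $\R^{n\times2k}$ is integral on it. Hence its vectors of length less than $1$ span an isotropic subspace, and at most $kn$ minima are less than $1$. It follows that $\lambda_{kn}\le L^{O(1)}T^{-1/2}$.

We thus have $kn$ linearly independent integral pairs $(A_\nu,B_\nu)$ with
\[
|A_\nu|\le L^{O(1)},\qquad|B_\nu+QA_\nu Y|\le L^{O(1)}/T.
\]
If the $A_\nu$ were dependent, they would satisfy an integral relation with coefficients $L^{O(1)}$. For large $C_1$ the same combination of the $B_\nu$ would have entries less than $1$ in absolute value, and would vanish. This is impossible. Let $q$ be the index in $\Z^{n\times k}$ of the lattice generated by the $A_\nu$. By Cramer's rule, $q$ times any matrix unit is an integral combination of the $A_\nu$ with coefficients $L^{O(1)}$. The lemma follows.
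\end{proof}

We can now replace the factor $T^\eps$ in~\eqref{eq.aux} by $L^\eps$.

\begin{proposition}\label{prop.repulsion}
For all $L\ge1$ and $T\ge3$ we have $\int_{\fM(L)}\alpha_T(Y)^\delta\,d^*Y\ll L^\eps$.
\end{proposition}
\begin{proof}
We may assume that $L$ is large. Let $C$ be a large constant and put $T_0=L^C$, $T_1=T/T_0$. By~\eqref{eq.aux} we may assume $T\ge T_0^2$.

Let $Y,Y'\in\fM(L)$. By Lemma~\ref{lem.approx}, the matrices $Q_{11}Y$ and $Q_{11}Y'$ lie within $L^{C_1}/T$ of rational matrices with denominators at most $L^{C_1}$. These rational matrices either coincide or differ by at least $L^{-2C_1}$. On $\fM(L)$ the invariant and Euclidean distances agree up to a factor $L^{O(1)}$. For large $C$ we obtain the repulsion property
\[
\operatorname{dist}(Y,Y')\le1/T_1\qquad\text{or}\qquad\operatorname{dist}(Y,Y')\ge3/T_0.
\]
So if $\{Y_\nu\}$ is a maximal $3/T_0$-separated subset of $\fM(L)$, the balls of radius $1/T_1$ about the $Y_\nu$ cover $\fM(L)$.

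On such a ball write $Y=h(I+X/T_1)h^T$ with $hh^T=Y_\nu$ and $|X|\ll1$. Put $g=m(h)u(I)m(T_1^{-1/2}I)$. Then $\tau_TY$ is close to $g\cdot(X+iI/T_0)$, and $g\cdot iI$ is close to $\tau_{T_1}Y_\nu$. Corollary~\ref{cor.horo}, applied to $\Lambda_Qg$ and boundedly many translates, bounds the integral of $\alpha_T^\delta$ over the ball by a constant times
\[
T_0^\eps\,T_1^{-R}\alpha_{T_1}(Y_\nu)^\delta=T_0^\eps L_{T_1}(Y_\nu)^{-\delta}\ll T_0^\eps L_{T_0}(Y_\nu)^{-\delta}=T_0^\eps\,T_0^{-R}\alpha_{T_0}(Y_\nu)^\delta.
\]
Here we used~\eqref{eq.monotone}. The balls of radius $1/T_0$ about the $Y_\nu$ are disjoint, and for large $C$ they lie in $\cB_{T_0}$. Therefore~\eqref{eq.aux} gives
\[
\sum_\nu T_0^{-R}\alpha_{T_0}(Y_\nu)^\delta\ll\int_{\cB_{T_0}}\alpha_{T_0}(Y)^\delta\,d^*Y\ll T_0^\eps.
\]
Since $T_0=L^C$, this completes the proof.
\end{proof}

Now let $\sigma$ lie in the strip of Theorem~\ref{thm.main}. This says exactly that
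\[
\xi=\frac12-\delta-\frac2n\Big|\sigma-\frac n4\Big|
\]
is positive. Put $\mathcal T=T^{2k+kn/2-R}$. We have $\alpha_T^{1/2}=T^{kn/4-R}\alpha_T^\delta L_T^{\delta-1/2}$ and $(\det Y)^{\sigma-n/4}\le\hgt(Y)^{|\sigma-n/4|}$. So~\eqref{eq.F} and Proposition~\ref{prop.aux} show that
\[
|F_T(Y)|(\det Y)^\sigma\ll\mathcal T\,\alpha_T(Y)^\delta L_T(Y)^{-\xi+\eps}\qquad(Y\in\cB_T).
\]
We split dyadically according to the size of $L_T(Y)\gg1$ and apply Proposition~\ref{prop.repulsion}. Together with Lemma~\ref{lem.mellin} this gives
\begin{align}
\int_\cF|F_T(Y)|(\det Y)^\sigma\,d^*Y&\ll\mathcal T,\label{eq.total}\\
\int_{\cF\setminus\fM(L)}|F_T(Y)|(\det Y)^\sigma\,d^*Y&\ll\mathcal T\,(L^{-\xi+\eps}+T^{-1}).\label{eq.minor}
\end{align}

\subsection{The major arcs}
From here on $Q$ is fixed whenever we let $T\to\infty$. For $X\in\cS$ put $\phi(X)=\det(I-iX)^{-n/2-2}$.

\begin{lemma}\label{lem.major}
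There is a constant $c_2\ne0$, depending only on $n$, $k$ and $\det Q$, with the following property. If $Y_0=hh^T$ is resonant and $Y=h(I+X/T)h^T$, then
\[
T^{-2k-kn/2}F_T(Y)(\det Y)^s=c_2\,\gamma(Y_0)(\det Y_0)^{s-n/2}\phi(X)e^{-i\tr X}+o(1)
\]
as $T\to\infty$, uniformly for bounded $X\in\cS$.
\end{lemma}
\begin{proof}
Split $A$ into residue classes on which $e^{\pi i\tr(Q[A]Y_0)}$ is constant. Each class gives a Riemann sum for a Gaussian integral, and so
\[
T^{-kn/2}\theta(Y_0+W/T)\longrightarrow\gamma(Y_0)(\det Q)^{-k/2}\det(W/i)^{-n/2}
\]
locally uniformly for $W\in\cH$. We have $\tau Y=Y_0+h(X+iI+O(1/T))h^T/T$. Hence
\[
T^{-kn/2}\theta(\tau Y)\longrightarrow\gamma(Y_0)(\det Q)^{-k/2}(\det Y_0)^{-n/2}\det(I-iX)^{-n/2}.
\]
This holds in a complex neighbourhood of $\cS$, so it may be differentiated. In the variable $X$, the operator $T^{-2k}\mathscr D$ tends to $(-1)^k\det(\partial_X)^2$. By~\eqref{eq.cayley} this sends $\det(I-iX)^{-n/2}$ to a non-zero multiple of $\phi(X)$. Finally $\det(I+X/T)^s\to e^{-i\tr X}$.
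\end{proof}

The function $\det(I-iX)^{-z}$ is integrable on $\cS$ for $z>k$, as one sees by passing to eigenvalues. By~\eqref{eq.gamma}, $\phi$ is the Fourier transform of a continuous function which is positive on $\cP$. Fourier inversion at the point $I$ shows that the \emph{singular integral}
\[
\mathfrak I=\int_\cS\phi(X)e^{-i\tr X}\,dX
\]
is positive.

\subsection{Proofs of Theorem~\ref{thm.upper} and Theorem~\ref{thm.main} (i), (ii)}
\begin{proof}[Proof of Theorem~\ref{thm.upper}]
For $\sigma=n/4$, Lemma~\ref{lem.mellin} gives
\[
Z_k(Q,s)\ll T^{R/2}\Big(1+\int_{\cB_T}\alpha_T(Y)^{1/2}\,d^*Y\Big).
\]
On $\cB_T$ we have $1\le\alpha_T\ll T^{kn/2}$, and hence $\alpha_T^{1/2}\ll(1+T^{kn/4-R})\alpha_T^\delta$. The bound for $Z_k$ now follows from~\eqref{eq.aux}. The bound for $E_k$ follows from~\eqref{eq.ZE}, since $\operatorname{Re}(2s-j)\ge1$ and so $1/\zeta(2s-j)\ll T^\eps$.
\end{proof}

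\begin{proof}[Proof of Theorem~\ref{thm.main} (i) and (ii)]
Note that $\mathcal T=T^{2k+k\sigma-R/2}\,T^\mu$. Part (i) is therefore a consequence of~\eqref{eq.ZI} and~\eqref{eq.total}.

Identify $\cF$ with $\cP/\Gamma$. Given a finite set $\mathcal Y$ of inequivalent resonant matrices and $\rho>0$, let $\mathfrak N$ be the union over $Y_0=hh^T\in\mathcal Y$ of the images of the sets $\{h(I+X/T)h^T:\|X\|\le\rho\}$. For large $T$ these images are disjoint, and each is covered $\frac12|\Aut Y_0|$ times. Also $d^*Y\sim T^{-R}dX$. By Lemma~\ref{lem.major},
\begin{multline}\label{eq.majorsum}
\mathcal T^{-1}\int_{\mathfrak N}F_T(Y)(\det Y)^s\,d^*Y\\
=2c_2\sum_{Y_0\in\mathcal Y}\frac{\gamma(Y_0)}{|\Aut Y_0|}(\det Y_0)^{s-n/2}\int_{\|X\|\le\rho}\phi(X)e^{-i\tr X}\,dX+o(1).
\end{multline}
The same formula holds with absolute values inside the sum and both integrals. Taking $\rho=1$ and comparing with~\eqref{eq.total}, we see that~\eqref{eq.series} converges absolutely.

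Fix a large $L$. By Lemma~\ref{lem.approx}, for large $T$ every $Y\in\fM(L)$ lies in a fixed compact subset of $\cP$, and $Q\otimes Y$ is within $O_L(1/T)$ of a fixed finite set of rational tensors. Only tensors $Q\otimes Y_0$ with $Y_0\in\cP$ can occur for arbitrarily large $T$, and such $Y_0$ are resonant. So $\fM(L)\subset\mathfrak N$ for large $T$, provided that $\mathcal Y$ and $\rho$ are large enough in terms of $L$.

We combine~\eqref{eq.minor} with~\eqref{eq.majorsum}. Let first $T\to\infty$, then let $\mathcal Y$ exhaust the resonant classes and $\rho\to\infty$, and finally let $L\to\infty$. This yields
\[
\mathcal I(s)=\mathcal T\,\big(2c_2\,\mathfrak I\,\fS(Q,s)+o(1)\big).
\]
Part (ii) follows from~\eqref{eq.ZI}.
\end{proof}

We record one more consequence of this argument. Take $\sigma=n/4$, and suppose that all members of $\mathcal Y$ lie in $\cF$ and have $\hgt(Y_0)\ge H$. By Proposition~\ref{prop.aux} we have $L_T\gg H^{n/2-\eps}$ on $\mathfrak N$ for large $T$. Using~\eqref{eq.minor} in place of~\eqref{eq.total}, we obtain
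\begin{equation}\label{eq.tail}
\sum_{\substack{Y\in\cF\text{ resonant}\\ \hgt(Y)\ge H}}\frac{|\gamma(Y)|}{|\Aut Y|}(\det Y)^{-n/4}\ll H^{-(n-2k-2)/4+\eps}\qquad(H\ge1).
\end{equation}

\section{Rational forms}\label{sec.rational}
Let $n\ge2k+3$ and suppose that $Q$ has even integral entries. Then the resonant matrices are the rational ones, and $\gamma$ extends to a function on $\cS(\Q)/\cS(\Z)$.

\begin{lemma}\label{lem.positive}
The series $\fS_0=\sum_{X\in\cS(\Q)/\cS(\Z)}\gamma(X)$ converges absolutely, and $\fS_0>0$.
\end{lemma}
\begin{proof}
Choose representatives in a compact unit cube inside $\cP$. This cube meets each $\Gamma$-orbit a bounded number of times, and $|\Aut Y|\ll1$. So absolute convergence follows from that of~\eqref{eq.series}.

The sum $\fS_0$ is the classical singular series of the $R$ integral quadratic forms $\frac12Q[A]_{ii}$ and $Q[A]_{ij}$ with $i<j$. It is therefore an absolutely convergent product of $p$-adic densities. By Hensel's lemma, each of these is positive if the system has a non-singular zero over $\Q_p$. Anisotropic forms over $\Q_p$ have dimension at most $4$, so $Q$ has Witt index at least $\lceil(n-4)/2\rceil\ge k$. Thus $Q[A]=0$ has a $p$-adic solution of rank $k$. At this point the derivative $B\mapsto A^TQB+B^TQA$ is surjective, as required.
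\end{proof}

\begin{lemma}\label{lem.average}
There is a constant $c_3>0$ such that, as $P\to\infty$,
\[
\sum_{\substack{Y\in\cP(\Q)/\Gamma\\ P^k<\det Y\le2P^k}}\frac{\gamma(Y)}{|\Aut Y|}=(c_3\fS_0+o(1))P^R.
\]
\end{lemma}
\begin{proof}
Take a continuous function $\chi\ge0$ on $\cP$, homogeneous of degree $0$ and supported in $\cB$, with $\sum_{U\in\Gamma}\chi(Y[U])=1$. To construct it, start from such a function which equals $1$ on $\cF$ and divide by its sum over $\Gamma$, which is locally finite. Let $\psi$ be the restriction of $\chi$ to $1<\det Y\le2$. The sum in question equals
\[
\sum_{Y\in\cP(\Q)}\gamma(Y)\psi(Y/P).
\]

Put $\vartheta=1/(4R)$. A term with $y_1<P^{-\vartheta}$ has $\hgt(Y)\ge P^{k+2\vartheta}$, and equivalent points of $\cB$ have comparable heights. By~\eqref{eq.tail} these terms contribute
\[
\ll P^{kn/4-(k+2\vartheta)(n-2k-2)/4+\eps}\ll P^{R-\vartheta/2+\eps}.
\]

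We sort the remaining terms into classes $X$ modulo $\cS(\Z)$, and into dyadic cells according to the sizes of the $y_i/P$. On $\cB$ we have $Y_{ij}\ll y_i$ for $i\le j$. So the number of points of one class in one cell is
\[
\ll\prod_i(1+y_i)^{k+1-i},\qquad\text{while}\qquad\prod_iy_i^{k+1-i}\asymp\frac{P^R}{\Delta(y)}.
\]
If $P^{-\vartheta}\le y_1<1$, then $\Delta(y)\gg(y_k/y_1)^{1/2}\gg P^{1/2}$. Such cells contain $O(P^{R-1/4+\eps})$ points of the class in total. Any other cell contains $O(P^R/\Delta(y))$ points. The sum of $\Delta(y)^{-1}$ over the cells converges, since the determinant and the ratios $y_{i+1}/y_i$ determine a cell up to $O(1)$ possibilities.

On each fixed cell we have a Riemann sum of mesh $1/P$. By dominated convergence, the sum of $P^{-R}\psi(Y/P)$ over the remaining terms in the class $X$ tends to $c_3=\int\psi(Y)\,dY>0$. It is also bounded uniformly in $X$. We multiply by $\gamma(X)$ and sum over $X$, using Lemma~\ref{lem.positive}.
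\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main} (iii)]
If $Q$ is not proportional to a rational matrix, then~\eqref{eq.series} is empty, and part (ii) gives $Z_k(Q,\sigma+it)=o(t^\mu)$.

Otherwise we may rescale $Q$ so that it has even integral entries. This changes $|Z_k(Q,\sigma+it)|$ only by a constant factor. Collecting the terms of equal determinant gives an absolutely convergent series
\[
\fS(Q,s)=\sum_{r\in\Q_{>0}}b(r)\,r^{s-n/2}.
\]
By Lemmas~\ref{lem.positive} and~\ref{lem.average}, not all $b(r)$ vanish. Hence
\[
\lim_{T\to\infty}\frac1T\int_0^T|\fS(Q,\sigma-it)|^2\,dt=\sum_r|b(r)|^2r^{2\sigma-n}>0,
\]
so $\fS(Q,\sigma-it)$ does not tend to zero. An application of part (ii) completes the proof.
\end{proof}

\end{document}
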